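\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{Tempered fundamental groups of curves\\ in equal characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every isomorphism between the geometric tempered
fundamental groups of two hyperbolic Mumford curves in odd equal
characteristic comes from a unique isomorphism of the curves.
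The same holds for all curves with resolution of nonsingularities.
As an application, we describe the absolute Galois group of
$\F_p((t))$ by outer automorphisms of the tempered fundamental group
of $\PP^1\setminus\{0,1,\infty,t\}$.
\end{abstract}

\section*{Introduction}
Let $p$ be an odd prime, let $K=\F_p((t))$, and let $\C$ be the
completed algebraic closure of $K$.
A hyperbolic curve $X$ over $\C$ has a tempered fundamental group
$\Pi_X$ in the sense of Andr\'e \cite{An}.
We use the version which is tame at the cusps.
The anabelian problem for this group asks whether $\Pi_X$ alone,
without a Galois action, determines $X$, and whether all isomorphisms
between such groups are geometric.

The problem has been studied mainly over $\mathbb{C}_p$.
There Mochizuki recovered the dual graph of the stable reduction
\cite{Mo}, and Lepage recovered its metric for Mumford curves
\cite{Le1}.
In \cite{Le2}, Lepage recovered the period of a once-punctured Tate
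curve up to conjugacy, and the topological Berkovich space of any curve
with resolution of nonsingularities.
The last property goes back to Tamagawa \cite{Ta2}, and was proved for
all hyperbolic curves over $\overline{\mathbb{Q}}_p$ by
Mochizuki-Tsujimura \cite{MT}.
Tsujimura showed that the $p$-adic Grothendieck-Teichm\"uller group
surjects onto the absolute Galois group of $\mathbb{Q}_p$ \cite{Ts}.
In characteristic $p$, Tamagawa proved that a curve of genus zero over
$\overline{\F}_p$ is determined by its profinite tame fundamental group
(\cite{Ta1}, cf.\ \cite{HYZ}).

We solve the problem in equal characteristic for Mumford curves.
If $X_1$ and $X_2$ are two such curves, we show that
\[
 \Isom(X_1,X_2)\longrightarrow
 \Isom(\Pi_{X_1},\Pi_{X_2})/\Inn(\Pi_{X_2})
\]
is bijective, where the source consists of the isomorphisms of schemes
lying over an automorphism of the topological field $\C$.
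Thus the group recovers the base field as well as the curve.
The result extends to curves having a covering which dominates a
Mumford curve. In particular, it applies to every curve over
$\overline K$ after enough points are removed.

In fact, we prove the bijectivity for all curves with resolution of
nonsingularities, and we prove this property for the curves just named.
We do not prove the property for an arbitrary non-isotrivial curve, and
we do not treat $p=2$.
Some hypothesis is necessary, since the map is not injective for curves
defined over $\overline{\F}_p$.

We recover points from compact subgroups as in \cite{Mo} and \cite{Le2}.
The use of splitting radii of wild torsors, and the production of new
components from zeros of differential forms, are also ideas of Lepage.
The main new step concerns Artin-Schreier torsors on a disk.
Their splitting radii measure the absolute values of derivatives, and
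we show that an additive map respecting these values forces the map on
points to be semilinear and analytic.
The same torsors then extend this map to the whole curve.

\subsection*{Notation}
We write $\F$ for the algebraic closure of $\F_p$ in $\C$, and $\OO_\C$
for the ring of integers of $\C$.
Curves over $\C$ are regarded as Berkovich spaces, and affinoids are
strict.
The smooth compactification of a curve $Y$ is denoted by $\overline Y$,
and the points of $\overline Y\setminus Y$ are called cusps.
A closed disk in $Y$ is an affinoid domain of $Y$ isomorphic to the unit
disk.
When a coordinate is given, $D(x,r)$ denotes the closed disk with center
$x$ and radius $r\in|\C^\times|$.
We write $U^{(2)}$ for the set of points of type $2$ in $U$, and
$\|\cdot\|$ for the supremum norm.

\section{Tempered fundamental group}
In this section, we fix the terminology and collect standard facts.
We refer to \cite{Be}, \cite{BPR} and \cite{FvdP} for the basic theory
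of analytic curves.

Let $X$ be a hyperbolic curve over $\C$.
A covering of $X$ means a connected finite \'etale cover which is tamely
ramified over the cusps.
For a Galois covering $Y$, let $Y^\infty$ be the universal topological
cover of $\overline Y$.
It is uniquely arcwise connected.
The group $\Gal(Y^\infty/\overline X)$ is an extension of $\Gal(Y/X)$ by
a free group of finite rank.
We put
\[
 \Pi_X=\varprojlim_Y\Gal(Y^\infty/\overline X),\qquad
 \widetilde X^{(2)}=\varprojlim_Y\,(Y^\infty)^{(2)},
\]
where $Y$ runs through the pointed Galois coverings.
The prodiscrete group $\Pi_X$ injects into its profinite completion
$\widehat\Pi_X$, which is the tame fundamental group of $X$.
The open subgroups of finite index are the groups $\Pi_Y$ of the
coverings, and $Y^{(2)}=\Pi_Y\backslash\widetilde X^{(2)}$.

Let $\Sigma_X\subset\overline X$ be the skeleton of the stable marked
model, including the legs which end at the cusps.
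It is connected, and its complement is a disjoint union of open disks.
For a covering $Y$, the inverse image of $\Sigma_X$ lies in $\Sigma_Y$.
A circuit of $X$ means an embedded circle in $\overline X$ or an embedded
arc joining two cusps. Every circuit lies in $\Sigma_X$.

We say that a cover defined over a part of $\overline X$ is split by $Y$
if its normalized pullback to $\overline Y$ is trivial.

\begin{prop}\label{tame}
\begin{enumerate}
\item[(i)] Let $\eta\in\Sigma_X$ be of type $3$.
Every finite tame extension of the completed residue field
$\mathscr{H}(\eta)$ is split by a covering of $X$.
\item[(ii)] For $c\in H^1(X,\Z/2)$, let $N(c)\subset X^{(2)}$ be the set
of points over which $c$ is not split.
The minimal infinite sets of the form $N(c)$ are exactly the sets
$\gamma^{(2)}$ for the circuits $\gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
Galois coverings of degree prime to $p$ correspond to admissible covers
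of the stable reduction (cf.\ \cite{Sa}, \cite{ABBR}).
The decomposition group of an edge or a leg in the prime-to-$p$
fundamental group is $\prod_{\ell\neq p}\Z_\ell$, and this is the whole
tame Galois group of $\mathscr{H}(\eta)$. This gives (i).

A double cover is split off the skeleton.
On an open edge or leg it is split everywhere or nowhere, and an even
number of non-split branches meet at each vertex.
Hence an infinite $N(c)$ contains some $\gamma^{(2)}$.
Conversely, let $\gamma$ be a circuit.
At each vertex on $\gamma$ we take a double cover of the residue curve
branched exactly at the two directions of $\gamma$, and elsewhere we take
trivial covers. The resulting admissible cover lifts to a class $c$ with
$N(c)=\gamma^{(2)}$.
\end{proof}

\begin{defn}
A closed disk $\Delta\subset X$ is essential if some covering of $X$ has
a point of positive genus above $\Delta$.
We say that $X$ has resolution of nonsingularities if every closed disk
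in $X$ is essential.
\end{defn}

A covering is trivial over small disks, and a point above a point of
positive genus has positive genus.
Using Galois closures, we see that a covering of $X$ has resolution of
nonsingularities if and only if $X$ does.

\begin{defn}
A hyperbolic curve is a Mumford curve if it is defined over
$\overline K$ and its stable marked reduction is singular with rational
components.
It is of Mumford type if one of its coverings has a non-constant
morphism to a Mumford curve.
\end{defn}

\section{Gluing of coverings}
Let $Y$ be a hyperbolic curve over $\C$.
We construct coverings of $Y$ with prescribed local behavior.
See \cite{OA} for a result of this kind in mixed characteristic.

\begin{lem}\label{glue}
Let $U\subset\overline Y$ be an open subset whose boundary is a finite
set of points of type $3$.
Let $Z$ be a finite cover of constant degree of a neighborhood of the
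closure of $U$, \'etale outside the cusps and tame at the cusps.
If a covering of $Y$ splits $Z$ over the boundary of $U$, then some
covering of $Y$ splits $Z$ over $U$.
\end{lem}
\begin{proof}
Let $Y'$ be the given covering.
The pullback of $Z$ is trivial near each point above the boundary of $U$.
Hence we can glue its part over $U$ to a trivial cover of the rest of
$\overline{Y'}$.
The result is algebraic by GAGA, and its components give coverings of
$Y$. A Galois covering which dominates them splits $Z$ over $U$.
\end{proof}

\begin{lem}\label{branch}
Let $Z\to\overline Y$ be a tamely ramified finite morphism of smooth
curves, and let $V\subset\overline Y$ be an affinoid.
Assume that every branch point in $Y$ lies outside $V$, and that all
small closed disks around it are essential.
Then some covering of $Y$ splits $Z$ over $V$.
\end{lem}
\begin{proof}
Around the branch points in $Y$ we take small open disks with boundary
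points of type $3$.
We may assume that their closures are disjoint from each other and from
$V\cup\Sigma_Y$, and that $Z$ is a union of Kummer covers near each
closure.
Let $Y'$ be a Galois covering with a point of positive genus above each
disk.
The connected graph $\Sigma_{Y'}$ contains these points and the inverse
image of $\Sigma_Y$.
So it contains one point, and hence all points, above the boundary of
each disk.
The claim follows from Proposition \ref{tame} (i) for $Y'$ and
Lemma \ref{glue}.
\end{proof}

\begin{prop}\label{dominate}
Assume that $Y$ has resolution of nonsingularities.
Every torsor under $\Z/2$ or $\Z/p$ on a connected affinoid
$V\subset\overline Y$ is split by a covering of $Y$.
\end{prop}
\begin{proof}
The rational functions without poles on $V$ are dense in $\OO(V)$.
Hence a $\Z/2$-torsor is given by the square root of a rational function
whose divisor is even on $V$, and Lemma \ref{branch} applies.

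Similarly, a $\Z/p$-torsor is given by $v^p-v=f$ with $f$ rational and
regular on $V$.
We put $P(v)=\epsilon v^{p+2}+v^p-v$ for $\epsilon\in\C^\times$.
The derivative $2\epsilon v^{p+1}-1$ has simple roots and the degree is
prime to $p$. So $P\colon\PP^1\to\PP^1$ is tamely ramified, and the same
is true of the normalized cover $Z\to\overline Y$ defined by $P(v)=f$.
For small $\epsilon$, the critical values of $P$ exceed $\|f\|_V$ in
absolute value, so that $Z$ is \'etale over $V$.
Moreover, by Weierstrass preparation, $P(v)-f$ has a monic factor over
$\OO(V)$ which tends to $v^p-v-f$ as $\epsilon\to0$.
Hence the torsor is an open and closed part of $Z|_V$ for small
$\epsilon$. We apply Lemma \ref{branch} again.
\end{proof}

\section{Resolution of nonsingularities}
We take $\sigma\in\overline K$ with $0<|\sigma|<1$, and put
$U=\PP^1\setminus\{0,1,\infty,1+\sigma\}$.
Let $x$ be the coordinate of $U$, let $u=x-1$, and let $B$ be the open
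disk $|u|<1$.

We choose a separable cubic $c(z)\in\F[z]$ with $c(1)\neq0$ such that
the family of elliptic curves
\[
 E_s\colon\ v^2=(z-1-s)\,c(z)\qquad(|s|<1)
\]
is supersingular at $s=0$. The origin is placed at a root of $c$.
The curve $E=E_\sigma$ is ordinary, because its $j$-invariant is not in
$\F$, and it has supersingular reduction.
We put $\omega=dz/v$.
The iterated Verschiebung $\mathsf{V}^k\colon E^{(p^k)}\to E$ is a
$\Z/p^k$-torsor.

We say that $\gamma\in\F[[u]]$ is allowable if $\gamma'(0)\neq0$ and
$\gamma(0)$ is not a root of $(z-1)c(z)$.
Then $z=\gamma(u)$ lifts to a morphism $a_\gamma\colon B\to E$.
We choose the sign of $v$ so that its reduction at $u=0$ depends only on
$\gamma(0)$.

\begin{lem}\label{realize}
Let $a\colon B\to E$ be a $\Z$-linear combination of morphisms
$a_\gamma$, and let $\Delta\subset B\cap U$ be a closed disk.
For every $k$, some covering of $U$ splits $a^*\mathsf{V}^k$ over
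$\Delta$.
\end{lem}
\begin{proof}
The torsor $a^*\mathsf{V}^k$ is additive in $a$, so we may assume
$a=a_\gamma$.
For $N\geq2$, we take a polynomial $\beta_0\in\F[z]$ of large degree
prime to $p$ such that
\[
 \beta_0(z)\equiv z \bmod (z-1)^N,\qquad
 \beta_0(\gamma(u))\equiv 1+u \bmod u^N .
\]
At a point other than $1$ and $\gamma(0)$, the vanishing of $\beta_0'$
and $\beta_0''$ imposes two independent conditions, since $p$ is odd.
Hence a general such $\beta_0$ is tamely ramified.
We take $n\equiv1\bmod p^N$ such that the critical values of $\beta_0$
and its values at the roots of $c$ lie in $\mu_n\cup\{0,\infty\}$.
Then $\beta=\beta_0^n$ satisfies the same congruences.
It is tame, is branched only over $\{0,1,\infty\}$, and sends the roots
of $c$ into this set.

There is $s$ with $\beta(1+s)=1+\sigma$ and $|s-\sigma|\leq|\sigma|^N$.
The composite
\[
 E_s^{(p^k)}\xrightarrow{\ \mathsf{V}^k\ }E_s
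 \xrightarrow{\ z\ }\PP^1\xrightarrow{\ \beta\ }\PP^1
\]
gives a covering of $U$.
There is also a branch of $\beta^{-1}$ on $B$ which is congruent to
$\gamma$ modulo $u^N$. It lifts to $a_N\colon B\to E_s$, and the covering
contains $a_N^*\mathsf{V}^k$ over $\Delta$.
As $N\to\infty$, the maps $a_N$ converge uniformly on $\Delta$ to
$a_\gamma$ in the total space of the family.
Pullbacks of a finite \'etale cover by sufficiently close maps from an
affinoid are isomorphic, by Hensel's lemma.
So the Galois closure of the covering works for large $N$.
\end{proof}

\begin{lem}\label{zero}
For every closed disk $\Delta\subset B\cap U$, there is $a$ as in
Lemma \ref{realize} such that $a^*\omega$ has a simple zero in $\Delta$.
\end{lem}
\begin{proof}
The separable closure of $\F((\sigma))$ is dense in $\C$.
So $\Delta$ contains a point $u=\tau$ which is separable over
$\F((\sigma))$ and satisfies $d\tau/d\sigma\neq0$.
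The field $L=\F((\sigma))(\tau)$ is finite and separable over
$\F((\tau))$, and is generated over it by $\sigma$.
We put $\partial=d/d\tau$ on $L$ and $e=\partial\sigma\neq0$.

For $b\in\F^\times$ with $c(1+b)\neq0$, we put
$f_b(u)=(b+u-\sigma)^{-1/2}$.
The vectors $(f_b(\tau),f_b'(\tau),f_b''(\tau))$ span $L^3$ over
$\F((\tau))$ if $p\geq5$, and span $L^2\oplus0$ if $p=3$.
Indeed, otherwise we would have
\[
 \sum_\iota R_\iota(b)\sqrt{b+\tau-\iota(\sigma)}=0
\]
for infinitely many $b$, where $\iota$ runs through the
$\F((\tau))$-embeddings of $L$ in $\C$ and the rational functions
$R_\iota$ are not all zero.
Then the norm of the left hand side vanishes identically in $b$.
This is impossible, because the $\iota(\sigma)$ are distinct and so the
square roots are linearly independent over $\C(b)$.

Hence there are finitely many $g_b\in\F((u))$ such that the functions
$\Phi_j=\sum_b g_bf_b^{(j)}$ satisfy
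\[
 \Phi_0(\tau)=\sigma^2,\qquad\Phi_1(\tau)=-2\sigma,\qquad\Phi_2(\tau)=0 .
\]
The derivative of $\Phi_j$ with respect to $\sigma$ is $-\Phi_{j+1}$.
The chain rule gives
\[
 \Phi_j'(\tau)=\partial(\Phi_j(\tau))+e\,\Phi_{j+1}(\tau),\qquad
 \Phi_0''(\tau)=\partial(\Phi_0'(\tau))+e\,\Phi_1'(\tau).
\]
Therefore $\Phi_0'(\tau)=0$ and $\Phi_0''(\tau)=-2e^2\neq0$.
We multiply all $g_b$ by a power of $u^p$ so that they lie in $\F[[u]]$.
The function $\Phi_0'$ still has a simple zero at $\tau$.

For $M\geq1$, we put
\[
 \gamma_b=1+b+u,\qquad
 \widetilde\gamma_b=\gamma_b+u^{pM}g_b\,c(\gamma_b)^{1/2},\qquad
 a=\sum_b\bigl(a_{\widetilde\gamma_b}-a_{\gamma_b}\bigr),
\]
where the square root is chosen so that
$a_{\gamma_b}^*\omega=c(\gamma_b)^{-1/2}f_b\,du$.
By Taylor expansion,
\[
 a^*\omega=u^{pM}\bigl(\Phi_0'+u^{pM}\Psi_M\bigr)\,du
 \quad\textrm{with }\Psi_M\in\OO_\C[[u]].
\]
Since $0<|\tau|<1$, this form has a simple zero in $\Delta$ for large
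$M$.
\end{proof}

\begin{prop}\label{four}
The curve $U$ has resolution of nonsingularities.
\end{prop}
\begin{proof}
Let $\Delta\subset B\cap U$ be a closed disk.
We take $a$ as in Lemma \ref{zero}, with a simple zero $\tau$ of
$a^*\omega$.
Translations of $E$ preserve the torsor $\mathsf{V}^k$, so we may
translate $a$ to have $a(\tau)=0$.

Since the reduction is supersingular, the kernel of $\mathsf{V}^k$ lies
in the open unit disk of the formal group of $E^{(p^k)}$.
Let $s_k$ be the least absolute value of a non-zero point of the kernel.
The kernel contains a Frobenius twist of that of $\mathsf{V}$, so
$s_k\leq s_1^{p^{k-1}}$ tends to $0$.
The map $\mathsf{V}^k$ makes $D(0,s_k)$ a Galois cover of a disk
$D(0,r_k)$ with $r_k\leq s_k$.
Its group is a non-trivial $p$-group, and acts faithfully by
translations on the reduction of $D(0,s_k)$.
So the reduction of this cover is a separable additive polynomial $A$ of
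degree at least $p$.

For large $k$, the map $a$ sends a closed disk in $\Delta$ around $\tau$
onto $D(0,r_k)$, with reduction $y\mapsto y^2$.
Above this disk, $a^*\mathsf{V}^k$ has a point with residue curve
$A(w)=y^2$, of genus $(\deg A-1)/2>0$.
Hence $\Delta$ is essential by Lemma \ref{realize}.

Next, let $\Delta\subset U$ be a closed disk disjoint from $B$.
We take an open disk $B'\subset B\cap U$ and an automorphism $m$ of
$\PP^1$ with $m(\PP^1\setminus B')\subset B\cap U$.
Some covering of $U$ has a point of positive genus above $m(\Delta)$.
Its pullback by $m$ is branched only at points of $B'$.
By the first case and Lemma \ref{branch}, a covering of $U$ splits this
pullback over $\Delta$. So $\Delta$ is essential.
\end{proof}

\begin{thm}\label{RNS}
A hyperbolic curve of Mumford type has resolution of nonsingularities.
\end{thm}
\begin{proof}
The image of a closed disk by a non-constant morphism contains a closed
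disk, and coverings can be pulled back.
So it suffices to treat a Mumford curve $Y$.
We write $\overline Y=\Gamma\backslash\Omega$, where $\Gamma$ is a
Schottky group over $\overline K$, possibly trivial.
Let $\Lambda\subset\PP^1(\overline K)$ be the union of the limit set and
the inverse image of the cusps.
The part in $\Omega$ of the convex hull of $\Lambda$ is the inverse image
of $\Sigma_Y$.
It has at least two branch points, since the reduction is singular.
After a change of coordinate, we may therefore assume that $\Lambda$
contains $\{0,1,\infty,1+\sigma\}$ for some $\sigma$ as above.

We lift a given closed disk of $Y$ to $\Delta\subset\Omega$.
By Proposition \ref{four}, a covering $Z$ of $U$ has a point of positive
genus above $\Delta$.
The limit set is compact. So it is covered by finitely many small
disjoint open disks, centered at limit points and with boundary points of
type $3$, near whose closures $\overline Z$ is a union of Kummer covers.
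We take these disks so small that they miss $\Delta$ and their boundary
points lie in the convex hull of $\Lambda$.
Their complement is a compact subset of $\Omega$.
Since $\Gamma$ is residually finite, a neighborhood of it embeds in
$\Gamma'\backslash\Omega$ for a subgroup $\Gamma'$ of finite index.
By Proposition \ref{tame} (i) and Lemma \ref{glue} on this curve, a
covering of $Y$ splits $Z$ over $\Delta$.
Hence the given disk is essential.
\end{proof}

\section{Points and connected components}
From now on, let $X_1$ and $X_2$ be hyperbolic curves over $\C$ with
resolution of nonsingularities, and let
$\alpha\colon\Pi_{X_1}\to\Pi_{X_2}$ be an isomorphism of topological
groups.
The symbols $Y_1$ and $Y_2$ always denote coverings with
$\alpha(\Pi_{Y_1})=\Pi_{Y_2}$.

\begin{lem}\label{points}
There is a unique $\alpha$-equivariant bijection
$h\colon\widetilde X_1^{(2)}\to\widetilde X_2^{(2)}$.
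\end{lem}
\begin{proof}
We call a compact subgroup $G\subset\Pi_{X_i}$ large if its image in
$\Gal(Y_i/X_i)$ surjects onto $(\Z/2)^2$ for some Galois covering $Y_i$.
This notion is preserved by $\alpha$.

Let $G$ be large, and let $Y_i$ be as in the definition.
The group $G$ acts on $Y_i^\infty$ through a finite quotient, so its
fixed set is non-empty and arcwise connected.
The stabilizer in $\Gal(Y_i/X_i)$ of a point which is not of type $2$ is
an extension of a cyclic group by a $p$-group.
Hence all fixed points have type $2$.
Every non-trivial arc contains points of type $3$, so there is exactly
one fixed point.
Passing to the limit, we see that $G$ fixes exactly one point of
$\widetilde X_i^{(2)}$.

The stabilizer $G_\xi$ of any $\xi\in\widetilde X_i^{(2)}$ is compact.
It is large by Proposition \ref{dominate}, applied to the square roots of
two local units whose reductions at the image of $\xi$ are independent
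modulo squares.
We define $h(\xi)$ as the fixed point of $\alpha(G_\xi)$, which is the
only possible choice.
The same construction for $\alpha^{-1}$ gives the inverse.
\end{proof}

We also write $h$ for the induced bijections $Y_1^{(2)}\to Y_2^{(2)}$.
We say that subsets $U_i\subset\overline Y_i$ correspond if
$h(U_1^{(2)})=U_2^{(2)}$.
Since $h$ preserves the sets $N(c)$, circuits correspond to circuits by
Proposition \ref{tame} (ii).

\begin{lem}\label{comp}
Let $U_1$ and $U_2$ correspond.
Assume that both are affinoids, or that both are complements of finite
sets of points of type $2$.
Then their connected components correspond.
\end{lem}
\begin{proof}
Let $\xi$ and $\xi'$ be points of type $2$ in one component of $U_1$.
By symmetry, it suffices to show that $h(\xi)$ and $h(\xi')$ lie in one
component of $U_2$.
In a sufficiently fine semi-stable model of $\overline Y_1$, the two
points are vertices joined by a path in $U_1$.
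So we may assume that they are the ends of an edge $I\subset U_1$.

Let $V\subset U_1$ be the tube of a small affine neighborhood of the node
attached to $I$.
We take $y,y'\in\OO(V)$ of norm $1$ whose reductions are coordinates on
the two branches of the node, each vanishing on the other branch.
For general $b,b'\in\F$, and after shrinking $V$, the function
$(1+by)(1+b'y')$ is a unit whose square root defines a double cover which
is non-split exactly over $\xi$ and $\xi'$.
The inverse image of $I$ in this cover is a circle.

By Proposition \ref{dominate}, a covering $Y_1'$ splits the double cover.
Lifting the circle to $\overline{Y_1'}$ until the lift meets itself, we
obtain an embedded circle which maps onto $I$
(cf.\ \cite[Proposition 2.2]{IT}).
The image in $\overline Y_2$ of the corresponding circuit is connected and
contains $h(\xi)$ and $h(\xi')$.
Its points of type $2$ lie in $U_2$, and so the whole image does, by the
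assumption on $U_2$.
\end{proof}

\begin{prop}\label{transport}
Let $V_i\subset\overline Y_i$ be corresponding connected affinoids.
Let $m=p$, or let $m=2$ and assume that the $V_i$ contain no cusps.
Then $\alpha$ induces an isomorphism
\[
 T\colon H^1(V_1,\Z/m)\longrightarrow H^1(V_2,\Z/m),
\]
compatible with restriction to corresponding connected affinoids.
For $f\neq0$, the torsors $f$ and $Tf$ can be realized as corresponding
affinoids in coverings, in such a way that $h$ is $\Z/m$-equivariant on
them.
\end{prop}
\begin{proof}
Let $G_{V_i}\subset\widehat\Pi_{Y_i}$ be the stabilizer of a compatible
system of components above $V_i$.
By Lemma \ref{comp}, we can choose the systems to correspond, and then
$\alpha$ induces $G_{V_1}\cong G_{V_2}$.
Proposition \ref{dominate} gives
$H^1(V_i,\Z/m)=\mathrm{Hom}(G_{V_i},\Z/m)$.
Here we use that a tame $\Z/p$-torsor is unramified at the cusps.
This defines $T$.

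Let $Y_1'$ be a Galois covering of $Y_1$ which splits $f$, and let
$H\subset\Gal(Y_1'/Y_1)$ be the image of the kernel of $f$ on $G_{V_1}$.
The image of the chosen component in $\overline{Y_1'}/H$ is the torsor
$f$. The corresponding construction on the second curve gives $Tf$, and
the equivariance follows from that of $h$.
\end{proof}

A closed subdisk of a disk consists of its boundary point $\xi$ and the
points which $\xi$ separates from the boundary of the larger disk.
Hence, by Lemma \ref{comp}, the closed subdisks of two corresponding open
or closed disks correspond.
Moreover, corresponding disks exist.
Indeed, for $\xi\in X_1^{(2)}$, the components of
$\overline X_1\setminus\{\xi\}$ and $\overline X_2\setminus\{h(\xi)\}$
correspond, and all but finitely many of them are open disks without
cusps.

\section{Morphism between disks}
Let $D$ be the closed unit disk with coordinate $z$.
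The group $H^1(D,\Z/p)$ is the quotient of $\OO(D)$ by the elements
$g^p-g$.
Constants and functions of norm less than $1$ have trivial class, and
$az^{pi}$ is equivalent to $a^{1/p}z^i$.
So every class is represented by a reduced polynomial, by which we mean
$f=\sum_{p\nmid i}a_iz^i$.

Assume that $f$ is reduced and $\|f\|\geq1$.
Its leading form has degree prime to $p$.
Hence its class is non-zero, and $\|f\|$ is the least norm of a
representative. We denote this number by $|f|_D$.
We write $\deg_Df$ for the largest $i$ with $|a_i|=\|f\|$, and $D_f$ for
the torsor $v^p-v=f$.
The same polynomial is reduced on each $D(0,r)$.
So there is a least $r$ for which the class is non-zero on $D(0,r)$, and
there its norm is $1$.
From that radius on, $\log|f|_{D(0,r)}$ is piecewise linear in $\log r$,
with right slope $\deg_{D(0,r)}f$.
The same description applies at any other center.

\begin{lem}\label{AS}
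\begin{enumerate}
\item[(i)] For a non-zero class $f$, we have
$\dim H^1(D_f,\Z/2)=(p-1)(\deg_Df-1)$.
\item[(ii)] Let $g$ be a function bounded by $R\geq1$ on the open disk of
radius $1$ around $x$, and let $r<R^{-1/2}$.
The class of $g$ vanishes on $D(x,r)$ if and only if $|g'(x)|\,r<1$.
\end{enumerate}
\end{lem}
\begin{proof}
We put $d=\deg_Df$.
Let $W$ be the cover $v^p-v=f$ of an open disk of radius slightly greater
than $1$.
On $|z|>1$ the term $a_dz^d$ dominates.
So $W$ is a wide open curve with one end, and $z$ and $v$ have degrees $p$
and $d$ in a coordinate $s$ on this end.
The form $dz$ has no zeros on $W$.
On the end we have $dz=-dv/f'(z)$, so that $dz/(ds/s)$ has degree
$d-p(d-1)$.
Hence the genus $g_W$ satisfies $2g_W-2=p(d-1)-d-1$, and $H^1(W,\Z/2)$ has
dimension $2g_W=(p-1)(d-1)$.
Shrinking $W$ to $D_f$, we obtain (i).

In (ii), the Taylor terms of $g$ of degree at least $2$ have norm at most
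$Rr^2<1$ on $D(x,r)$. So $g$ is equivalent there to $g'(x)(z-x)$.
\end{proof}

\begin{prop}\label{disk}
Let $D_i\subset Y_i$ be corresponding closed disks, and let $z$ identify
$D_1$ with the unit disk.
There are an automorphism $\rho$ of the topological field $\C$ and a
coordinate $w$ on $D_2$ such that $h$ is induced on $D_1$ by the
semilinear isomorphism $w=\rho(z)$.
\end{prop}
\begin{proof}
We first take any coordinate $w$ which identifies $D_2$ with the unit
disk.
By Proposition \ref{transport} and Lemma \ref{AS} (i), the map $T$
preserves the vanishing and the degree of classes on all corresponding
closed subdisks.

We begin with the radii.
For $|a|\geq1$, the minimal disks on which $az$ is non-zero are those of
radius $|a|^{-1}$.
The class $T(az)$ has degree $1$, so its minimal disks also have a common
radius.
Hence $h$ sends the disks of radius $r$ to those of a radius $\varphi(r)$,
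where $\varphi$ is increasing and $\varphi(1)=1$.

Next, we take $f=az^2$ and $r=|a|^{-1/2}<s\leq1$, and put
$\Delta=D(0,s)$.
The disk $D(0,r)$ is minimal for $f$, and $f$ has degree $2$ on all disks
containing it.
If $|x|=s$, then $D(x,r^2/s)$ is also minimal, and $f$ has degree $1$ on
$D(x,s')$ for $r^2/s\leq s'<s$.
Computing the norm of $Tf$ along these two chains of disks, we obtain
\[
 \Bigl(\frac{\varphi(s)}{\varphi(r)}\Bigr)^2=|Tf|_{h(\Delta)}
 =\frac{\varphi(s)}{\varphi(r^2/s)} .
\]
So $\varphi(s)\varphi(r^2/s)=\varphi(r)^2$, and therefore
$\varphi(r)=r^\kappa$ for some $\kappa>0$.
We raise the absolute value used on the second curve to a power so that
$\kappa=1$.
Then $|Tf|_{D_2}=|f|_{D_1}$ for every non-zero class $f$.
By completeness, the bijection of disks is induced by an isometric
bijection $h\colon\OO_\C\to\OO_\C$.

Let $R>1$ be in $|\C^\times|$, and choose a scalar $c_i$ of absolute value
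$R$ on the $i$-th side.
For $l=a+bz$ with $a,b\in\OO_\C$, let $g_l$ be a reduced representative of
$T\bigl(c_1(az+bz^2/2)\bigr)$. We put
\[
 S(l)=c_2^{-1}\,\frac{dg_l}{dw}\in\OO_\C[w].
\]
A reduced polynomial with trivial class has norm less than $1$.
So $S$ is additive up to errors of norm less than $R^{-1}$.
By Lemma \ref{AS} (ii), we have
\begin{equation}\label{norm}
 \max\bigl(|S(l)(h(x))|,R^{-1/2}\bigr)=\max\bigl(|l(x)|,R^{-1/2}\bigr)
 \qquad(x\in\OO_\C).
\end{equation}

Let $0<\delta<1$ and $R\geq\delta^{-4}$.
We write $\equiv$ for equality up to an error of absolute value at most
$\delta^2$.
We fix $x\in\OO_\C$.
For $a\in\OO_\C$, let $Q_a$ be the derivative of $S(a(z-x))$ at $h(x)$.
Let $|y|\leq\delta$.
By \eqref{norm}, we have $S(a(z-x))(h(x))\equiv0$ and
$S(a(z-x-y))(h(x+y))\equiv0$, and also $\|S(ay)\|\leq\delta$.
Hence
\begin{align}
 Q_a\bigl(h(x+y)-h(x)\bigr)&\equiv S(a(z-x))(h(x+y))\notag\\
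 &\equiv S(ay)(h(x+y))\equiv S(ay)(h(x)).\label{main}
\end{align}
Now let $|y|=\delta$.
By \eqref{norm}, the function $S(y)$ has constant absolute value $\delta$,
and so $|Q_1|=1$.
We apply \eqref{main} to the pairs $(1,y)$, $(a,y)$ and $(1,ay)$.
It follows that the three numbers
\begin{equation}\label{three}
 q_{x,y}(a)=\frac{h(x+ay)-h(x)}{h(x+y)-h(x)},\qquad
 \frac{S(ay)(h(x))}{S(y)(h(x))},\qquad \frac{Q_a}{Q_1}
\end{equation}
differ by at most $|y|$.

The first number does not depend on $R$, and the third does not depend on
$y$.
Taking $R$ large, we obtain $|q_{x,y}(a)-q_{x,y'}(a)|\leq|y|$ for
$0<|y'|\leq|y|$.
So the limit
\begin{equation}\label{rho}
 \rho_x(a)=\lim_{y\to0}q_{x,y}(a)
\end{equation}
exists, uniformly in $x$ and $a$, and $|\rho_x(a)|=|a|$.
The map $\rho_x$ is multiplicative, because
$q_{x,y}(ab)=q_{x,by}(a)\,q_{x,y}(b)$ for $b\neq0$.
It is additive by the second expression in \eqref{three}.

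The same expression shows that $h(x)\mapsto\rho_x(a)$ is a uniform limit
of analytic functions on $D_2$, since $S(y)$ is a unit.
Thus we have a ring homomorphism $\OO_\C\to\OO(D_2)$.
Each element of its image is a $p^n$-th power for all $n$, and hence is
constant. Therefore $\rho=\rho_x$ is independent of $x$.

Finally, \eqref{norm} for $l=y(z-x)$ gives
$S(yz)(h(x))\equiv S(xy)(h(x))$.
So $h(x)\mapsto\rho(x)$ is the uniform limit of the analytic functions
$S(yz)/S(y)$.
An isometric analytic map of the unit disk to itself is an automorphism.
Hence $\rho$ is surjective, and this limit is the required coordinate.
\end{proof}

\begin{cor}\label{linear}
In the situation of Proposition \ref{disk}, we have $T(az)=\rho(a)w$ for
all $a\in\C$.
\end{cor}
\begin{proof}
We may assume $|a|\geq1$.
The classes $az$ and $T(az)$ have degree $1$, so their torsors are closed
disks.
By Proposition \ref{transport}, we can apply Proposition \ref{disk} to
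these disks.
We obtain an equivariant semilinear isomorphism of the torsors, which lies
over $h$ on points.
Its field automorphism is $\rho$, because the limit \eqref{rho} is
unchanged by \'etale changes of the two local coordinates.
\end{proof}

\section{Isomorphism between curves}
We fix corresponding closed disks $D_i\subset X_i$.
After replacing $X_1$ by its twist by the automorphism $\rho$ of
Proposition \ref{disk}, we may assume that $h\colon D_1\to D_2$ is an
isomorphism over $\C$.

\begin{prop}\label{extend}
Let $Y_1$ and $Y_2$ be Galois over $X_1$ and $X_2$.
There is an isomorphism $F_Y\colon\overline Y_1\to\overline Y_2$ which
agrees with $h$ on the whole inverse image of a small closed disk around a
given point of $D_1(\C)$.
\end{prop}
\begin{proof}
We shrink the $D_i$ so that both coverings are trivial over them.
By Lemma \ref{comp}, the map $h$ identifies their sheets.
We give all sheets the coordinate $z$ of $D_1$, rescaled so that their
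radius is greater than $1$.
Let $V_i\subset\overline Y_i$ be the complement of the open disks $|z|<1$
in the sheets.
These are corresponding connected affinoids.
Both contain the union $A$ of the circles $|z|=1$, which contains their
Shilov boundaries.
Hence $\OO(V_i)\to\OO(A)$ is isometric.
Since $\Omega^1(V_i)$ is a finite projective module, it is a closed
subspace of $\Omega^1(A)=\OO(A)\,dz$.
We will show that $\OO(V_1)=\OO(V_2)$ in $\OO(A)$.

The map $d\colon\OO(V_2)\to\Omega^1(V_2)$ is a homomorphism of finite
modules over the affinoid algebra $\OO(V_2)^p$, which is its kernel.
So it has closed image, and there is a constant $M$ such that every $g$
satisfies $\|g-\phi^p\|\leq M\|g'\|$ for some $\phi\in\OO(V_2)$.
If $\|g\|>\max(4,2M\|g'\|)$, then $g-\phi^p+\phi$ has at most half the
norm of $g$.
Therefore every class in $H^1(V_2,\Z/p)$ has a representative $g$ with
\begin{equation}\label{small}
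 \|g\|\leq\max(4,2M\|g'\|).
\end{equation}

Let $f\in\OO(V_1)$.
For $c\in\C^\times$, let $g_c$ be a representative of $T(cf)$ which
satisfies \eqref{small}, and put $R=\max(1,\|cf\|,\|g_c\|)$.
Let $x\in A(\C)$ and $r<R^{-1/2}$.
By Lemma \ref{AS} (ii), the class of $cf-cf'(x)z$ vanishes on $D(x,r)$.
By Corollary \ref{linear}, so does the class of $g_c-cf'(x)z$.
Applying Lemma \ref{AS} (ii) again, we obtain
\[
 \|g_c'-cf'\|\leq R^{1/2}.
\]
Together with \eqref{small}, this gives $R=O(|c|)$ as $|c|\to\infty$.
Hence $c^{-1}dg_c$ tends to $df$, and $df\in d\OO(V_2)$.
By symmetry, $d\OO(V_1)=d\OO(V_2)$.

This common space is a finite $\OO(V_2)^p$-module, is stable under $f^p$,
and contains a form which is non-zero on every component of $A$.
So $f^p$ is integral over $\OO(V_2)$.
It also lies in the fraction field of $\OO(V_2)$, being a ratio of two
forms on $V_2$.
Hence $f^p\in\OO(V_2)$.
Its differential vanishes, so it is a $p$-th power in $\OO(V_2)$, and
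$f\in\OO(V_2)$.
By symmetry, $\OO(V_1)=\OO(V_2)$.

We obtain an isomorphism $V_1\to V_2$ which is the identity on $A$.
By the identity theorem, it agrees with $h$ on the annulus $|z|\geq1$ of
each sheet.
So it glues with $h$ to an isomorphism
$\overline Y_1\to\overline Y_2$, which is algebraic by GAGA.
\end{proof}

Recall that $\Isom(X_1,X_2)$ denotes the set of isomorphisms of schemes
lying over an automorphism of the topological field $\C$.

\begin{thm}\label{mainthm}
Let $X_1$ and $X_2$ be hyperbolic curves over $\C$ with resolution of
nonsingularities. Then the natural map
\[
 \Isom(X_1,X_2)\longrightarrow
 \Isom(\Pi_{X_1},\Pi_{X_2})/\Inn(\Pi_{X_2})
\]
is bijective. In particular, it is bijective for curves of Mumford type.
\end{thm}
\begin{proof}
Suppose that an automorphism of $X_1$ induces an inner automorphism of
$\Pi_{X_1}$.
By the uniqueness in Lemma \ref{points}, it fixes all points of type $2$,
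and hence all closed points.
So it multiplies each non-constant rational function $f$ by a constant.
Comparing $f$ with $f+1$, we see that the constant is $1$.
Thus the automorphism is the identity, and the map is injective.

Let $\alpha$ be given. We twist $X_1$ as above.
By the identity theorem, the isomorphisms $F_Y$ of
Proposition \ref{extend} are compatible with each other and equivariant
with respect to $\alpha$.
The cusps are exactly the points over which some covering ramifies.
So we obtain an isomorphism $F\colon X_1\to X_2$ and an element
$\gamma\in\widehat\Pi_{X_2}$ such that $\alpha=\gamma F_*\gamma^{-1}$.

The element $\gamma$ normalizes $\Pi_{X_2}$.
The proof of Lemma \ref{comp} produces circles above disjoint affinoids.
Hence $\Gal(Y_2^\infty/\overline Y_2)$ is free of rank at least $2$ for
all large $Y_2$.
Such a group is its own normalizer in its profinite completion by
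\cite[Lemma 6.1]{Mo}.
The same then holds for $\Gal(Y_2^\infty/\overline X_2)$, which contains
it as a normal subgroup of finite index.
Passing to the limit, we have $\gamma\in\Pi_{X_2}$, and the map is
surjective.
The last claim follows from Theorem \ref{RNS}.
\end{proof}

\begin{cor}
Let $X=\PP^1_\C\setminus\{0,1,\infty,t\}$.
The outer Galois action identifies the absolute Galois group of
$\F_p((t))$ with the subgroup of $\Out(\Pi_X)$ which fixes the conjugacy
class of the inertia group of each cusp.
\end{cor}
\begin{proof}
The curve $X$ is a Mumford curve.
By Theorem \ref{mainthm}, the subgroup consists of the elements of
$\Isom(X,X)$ which fix the four cusps.
These are given by the automorphisms of the topological field $\C$ which
fix $t$, and such automorphisms form the absolute Galois group of
$\F_p((t))$.
\end{proof}

\end{document}
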